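\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[inline]{enumitem}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\HQ}{\mathsf{H10}(\Q)}
\newcommand{\coNP}{\mathsf{coNP}}

\begin{document}

\title{The Complexity of Context-Freeness for Bounded Languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ginsburg and Spanier proved that a language $L\subseteq a_1^*\cdots a_n^*$ is
context-free if and only if its exponent vectors form a finite union of
stratified linear sets. In 1966, Ginsburg asked for an algorithm that tests a
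given semilinear set for this property. Such an algorithm is known for integral
polyhedra. Here, we show that the general problem is at least as hard as
Hilbert's tenth problem over $\Q$, even for intersections of two bounded
context-free languages. For a class of sets defined by subspace arrangements,
the two problems are Turing equivalent. We also prove that stratified
representations may need periods of doubly exponential size.
\end{abstract}

\maketitle

\section{Introduction}

The theory of bounded context-free languages goes back to two papers of Ginsburg
and Spanier \cite{GS64,GS66}. A language $L\subseteq a_1^*\cdots a_n^*$ is
determined by the set $S\subseteq\N^n$ of its exponent vectors. If $L$ is
context-free, then $S$ is semilinear. For this reason inclusion, equivalence and
disjointness are decidable for bounded context-free languages.

For $n\le2$, every semilinear set yields a context-free language. The language
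$\{a^mb^mc^m\mid m\in\N\}$ shows that this fails for $n=3$. Ginsburg and Spanier
found the exact condition: $S$ has to be a finite union of linear sets whose
periods are \emph{stratified}. This means that each period has at most two
non-zero entries and that the periods of each linear set are well-nested. We
call such a set $S$ \emph{stratifiable}.

The criterion is not an algorithm. A semilinear set has infinitely many
representations, and the given one may fail to be stratified although another
one is. In his book of 1966, Ginsburg \cite{Gin66} asked for a procedure that
decides whether a given semilinear set is stratifiable. This is known as
\emph{Ginsburg's problem} \cite{IS13}. Leroux, Penelle, and Sutre \cite{LPS14}
solved it for sets given by a single system of linear inequalities, where it is
$\coNP$-complete. To our knowledge, the general case has remained open, and no
obstacle to its decidability was known.

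Well-nested periods with two non-zero entries also occur in the work of Lohrey
and Zetzsche \cite{LZ16} on the knapsack problem in graph groups. They obtain
their algorithm by bounding the \emph{magnitude} of solution sets, that is, the
largest number in a semilinear representation. A computable bound on the
magnitude of stratified representations would solve Ginsburg's problem in the
same way. We show that such a bound would also bound the smallest rational
solutions of Diophantine equations.

\subsection*{Contributions.}
Let $\HQ$ denote Hilbert's tenth problem over $\Q$, which asks whether a given
integer polynomial has a rational zero. We prove the following results:
\begin{enumerate}[label=(\roman*)]
\item\label{c-hard} From a non-constant integer polynomial $f$ one can compute a
semilinear set $S_f$ that is stratifiable if and only if $f$ has a rational
zero. Hence, $\HQ$ many-one reduces to Ginsburg's problem. It even reduces to
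the question whether the intersection of two given bounded context-free
languages is context-free.
\item\label{c-equiv} The sets $S_f$ belong to a class of complements of subspace
arrangements on which Ginsburg's problem is Turing equivalent to $\HQ$.
\item\label{c-magn} There are stratifiable sets, defined by Boolean combinations
of linear equations of size polynomial in $k$, all of whose stratified
representations have magnitude doubly exponential in $k$. Their ordinary
semilinear representations need only exponential magnitude.
\end{enumerate}
Statement \ref{c-hard} is a reduction. We do not prove outright that Ginsburg's
problem is undecidable: we prove that a negative answer to Hilbert's tenth
problem over $\Q$ is a negative answer to Ginsburg's question. By \ref{c-equiv},
the converse holds on our class of instances. No result or conjecture about
$\HQ$ enters the proofs.

\subsection*{Overview of the proofs.}
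One step of our proof resembles the analysis of free products in \cite{LZ16}. There, a
solution is equipped with a well-nested certificate. The certificate singles out
\emph{compatible} periods, which can be added to the solution and, when the
exponents are large, removed from it. We borrow these terms for an unknown
stratified representation and draw the opposite conclusion about magnitudes.

We arrange the coordinates in two blocks, each of which encodes a vector in
$\Z^d$. A generic point of the set has many compatible periods. Since these are
well-nested, they leave only one linear form per block invariant. Thus, a
context-free language can in essence measure only two numbers $\varphi(u)$ and
$\chi(v)$ of a pair $(u,v)$, but it may choose the rational forms $\varphi$ and
$\chi$ freely. This yields an exact criterion for the stratifiability of
complements of subspace arrangements (Theorem~\ref{thm-char}).

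For \ref{c-hard}, we let $u$ and $v$ be polynomials and remove the graphs of the
maps ``multiply by a variable''. To avoid these graphs, $\chi$ has to be
evaluation at a rational point. One more subspace forces this point to be a zero
of $f$. Conversely, from one rational zero we obtain enough forms to cover the
whole set. Statement \ref{c-equiv} follows from the same criterion. For
\ref{c-magn}, we read off the zero from the periods.

\subsection*{Related work.}
Ibarra and Seki \cite{IS13} showed that Ginsburg's problem is equivalent to
certain synchronization problems for multitape machines. The result of
\cite{LPS14} concerns convex sets, whereas our sets are far from convex.

Stratified sets have mostly been used to prove that particular languages are
inherently ambiguous \cite{GU66} or are not intersections of few context-free
languages \cite{LW73,Bro14}. In particular, the description of the span of a
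stratified set through the components of its period graph
(Lemma~\ref{lem-noncrossing} and the first half of Lemma~\ref{lem-span}) is the
one used by Brough \cite{Bro14}. The choice of a highly divisible offset in
Lemma~\ref{lem-certified} is a form of the classical factorial argument for
pumping.

Describing the points of a variety as common eigenvectors of multiplication maps
is a standard method in computational algebra \cite[Chapter~2]{CLO05}. An earlier
combinatorial problem of the same difficulty as $\HQ$ is the realizability of
matroids over $\Q$, by a theorem of Sturmfels \cite{Stu87}.

\section{Semilinear Sets and Ginsburg's Problem}

We use the standard closure properties of context-free languages, see
\cite{Gin66}. We write $[1,n]=\{1,\ldots,n\}$ and $e_i$ for the $i$-th unit
vector. The \emph{support} of a vector is the set of its non-zero coordinates.
For a finite set $P\subseteq\N^n$, let $P^\oplus$ be the submonoid of $\N^n$
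generated by $P$, and let $\langle P\rangle$ be the subspace of $\Q^n$ spanned
by $P$.

A set $S\subseteq\N^n$ is \emph{semilinear} if it has a \emph{representation}
\begin{equation}\label{eq-rep}
S=\bigcup_{i=1}^r\,(b_i+P_i^\oplus)
\end{equation}
with $b_i\in\N^n$ and finite sets $P_i\subseteq\N^n$ of \emph{periods}. Following
\cite{LZ16}, the \emph{magnitude} of the representation is the largest entry of
any $b_i$ or any period. The semilinear sets are effectively the sets definable
in Presburger arithmetic \cite{GS66}. In particular, their equality is decidable.

Two sets $\{i,k\}$ and $\{j,\ell\}$ with $i<j<k<\ell$ are said to \emph{cross}. A
finite set $P\subseteq\N^n$ is \emph{stratified} if all its elements have
supports of size at most two, and no two of these supports cross. The
representation \eqref{eq-rep} is \emph{stratified} if every $P_i$ is, and $S$ is
\emph{stratifiable} if it has a stratified representation. For distinct letters
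$a_1,\ldots,a_n$, let
\[
L(S)=\{a_1^{x_1}\cdots a_n^{x_n}\mid(x_1,\ldots,x_n)\in S\}.
\]

\begin{thm}[Ginsburg and Spanier {\cite{GS66}, see \cite[Theorem~5.4.2]{Gin66}}]
\label{thm-GS}
For $S\subseteq\N^n$, the language $L(S)$ is context-free if and only if $S$ is
stratifiable.
\end{thm}

A grammar for $L(S)$ can be computed from a stratified representation.
\emph{Ginsburg's problem} is the following decision problem:

\smallskip\noindent
{\bf Input:} A representation of a semilinear set $S\subseteq\N^n$.

\smallskip\noindent
{\bf Question:} Is $S$ stratifiable?

\begin{rem}\label{rem-re}
One can enumerate all stratified representations and compare each of them with
$S$. Hence, the positive instances are recursively enumerable, and a stratified
representation can be computed whenever there is one. Moreover, the problem is
decidable if and only if the least magnitude of a stratified representation has
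a computable upper bound on the positive instances.
\end{rem}

\section{Hilbert's Tenth Problem over $\Q$}

The problem $\HQ$ is defined as follows:

\smallskip\noindent
{\bf Input:} A polynomial $f\in\Z[X_1,\ldots,X_k]$.

\smallskip\noindent
{\bf Question:} Is there $\xi\in\Q^k$ with $f(\xi)=0$?

\smallskip\noindent
The analogous problem over $\Z$ is undecidable by the theorem of Davis, Putnam,
Robinson, and Matiyasevich. For background on the rational case we refer to
\cite{Poo08}. A finite system of polynomial equations over $\Q$ is equivalent to
a single equation, obtained by summing squares. The \emph{height} of a fraction
$a/b$ in lowest terms is $\max\{|a|,|b|\}$.

\section{Arrangements and Probes}

Fix $d\ge1$ and let $n=4d$. We write a vector $x\in\Q^n$ as
$(x^{(1)},x^{(2)},x^{(3)},x^{(4)})$ with $x^{(j)}\in\Q^d$, and we define the
surjective linear map
\[
\delta\colon\Q^n\to\Q^d\times\Q^d,\qquad
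\delta(x)=(x^{(1)}-x^{(2)},\ x^{(3)}-x^{(4)}).
\]
Note that $\delta(\N^n)=\Z^d\times\Z^d$. For $i\in[1,d]$, we call $\{i,d+i\}$ a
\emph{left pair} and $\{2d+i,3d+i\}$ a \emph{right pair}. The kernel $K$ of
$\delta$ is spanned by the vectors $e_i+e_j$, where $\{i,j\}$ ranges over all
pairs. Any two distinct left pairs cross, and so do any two distinct right pairs.

An \emph{arrangement} is a finite non-empty set $\cV$ of linear subspaces of
$\Q^d\times\Q^d$, each given by a basis. It defines the set
\[
S(\cV)=\{x\in\N^n\mid\delta(x)\notin V\text{ for all }V\in\cV\}.
\]
This is a Boolean combination of linear equations, so a semilinear
representation can be computed from $\cV$.

\begin{defin}
A \emph{probe} is a map $\pi\colon\Q^d\times\Q^d\to\Q^2$ of the form
$\pi(u,v)=(\varphi(u),\chi(v))$, where $\varphi,\chi\colon\Q^d\to\Q$ are linear
forms, possibly zero. We write $\pi=(\varphi,\chi)$. The probe \emph{separates}
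a vector $z$ from $\cV$ if $\pi(z)\notin\pi(V)$ for all $V\in\cV$.
\end{defin}

Separation is not affected if we multiply $z$, $\varphi$ or $\chi$ by a non-zero
rational number. A vector in $\bigcup\cV$ is not separated by any probe.

\section{Stratifiable Arrangements}

This section establishes the criterion on which all our results rest:

\begin{thm}\label{thm-char}
Let $\cV$ be an arrangement. Then $S(\cV)$ is stratifiable if and only if every
$z\in(\Q^d\times\Q^d)\setminus\bigcup\cV$ is separated from $\cV$ by some probe.
\end{thm}

\subsection{From periods to probes}
We prove the ``only if'' direction in a quantitative form, which is needed in
Section~\ref{sec-magnitude}.

\begin{prop}\label{prop-necessary}
Suppose that $S(\cV)$ has a stratified representation of magnitude at most
$M\ge1$, and let $z\notin\bigcup\cV$. Then some probe $(\varphi,\chi)$ separates
$z$ from $\cV$, and the quotient of any two non-zero coefficients of $\chi$ has
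height at most $M^n$.
\end{prop}

\subsection*{Certified points}
The first step works for every semilinear representation.

\begin{lem}\label{lem-certified}
Let $S(\cV)=\bigcup_{i=1}^r(b_i+P_i^\oplus)$ and $z\notin\bigcup\cV$. Then there
are $i\in[1,r]$ and $P\subseteq P_i$ such that
\begin{enumerate}[label=(\roman*)]
\item $K\subseteq\langle P\rangle$, and
\item $z\notin V+\delta(\langle P\rangle)$ for all $V\in\cV$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $z$ has integer entries. Call a subset $P$ of some $P_i$
\emph{bad} if it violates (ii). For each bad set $P$, fix an identity
\begin{equation}\label{eq-bad}
z=v_P+\sum_{p\in P}c_{P,p}\,\delta(p)
\qquad\text{with } v_P\in\textstyle\bigcup\cV\text{ and }c_{P,p}\in\Q.
\end{equation}
There are only finitely many numbers $c_{P,p}$. Choose integers $t,T\ge1$ such
that all $t\,c_{P,p}$ are integers of absolute value at most $T$. Since $\cV$
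consists of linear subspaces, we have $tz\notin\bigcup\cV$. Therefore, the set
\[
F=\{x\in\N^n\mid\delta(x)=tz\}
\]
is contained in $S(\cV)$. A \emph{certificate} for $x\in F$ is an expression
\[
x=b_i+\sum_{p\in P_i}m_p\,p\qquad(m_p\in\N).
\]
A period $p\in P_i$ is \emph{compatible} with the certificate if $m_p\ge T$.

We claim that the set $P$ of compatible periods of a certificate is never bad.
Otherwise, consider
\[
x'=x-\sum_{p\in P}t\,c_{P,p}\,p .
\]
The coefficients $m_p-t\,c_{P,p}$ are non-negative integers, so
$x'\in b_i+P_i^\oplus\subseteq S(\cV)$. But \eqref{eq-bad} gives
$\delta(x')=tv_P\in\bigcup\cV$, a contradiction.

It remains to find a certificate whose compatible periods satisfy (i). Suppose
there is none. Then each $x\in F$ lies in an affine space
\begin{equation}\label{eq-affine}
b_i+\sum_{p\in P_i\setminus P}m_p\,p+\langle P\rangle
\qquad\text{with } 0\le m_p<T\text{ and }K\not\subseteq\langle P\rangle .
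\end{equation}
There are finitely many such spaces. Fix $x_0\in F$. Each space
\eqref{eq-affine} meets $x_0+K$ in a proper affine subspace of $x_0+K$, or not at
all. On the other hand, $F$ contains $x_0+(u,u,v,v)$ for all $u,v\in\N^d$. Hence,
$\N^{2d}$ is covered by finitely many proper affine subspaces of $\Q^{2d}$. This
is impossible, because a non-zero polynomial does not vanish on all of $\N^{2d}$.
\end{proof}

\subsection*{Well-nested periods}
Let $P\subseteq\N^n$ be stratified. Its \emph{period graph} has the vertex set
$[1,n]$, and its edges are the two-element supports of the periods in $P$. By a
\emph{component} we mean a connected component of this graph.

\begin{lem}\label{lem-noncrossing}
Let $C$ and $C'$ be components. If a two-element subset of $C$ crosses a
two-element subset of $C'$, then $C=C'$.
\end{lem}

\begin{proof}
Suppose $C\ne C'$ and $i<j<k<\ell$ with $i,k\in C$ and $j,\ell\in C'$. A path from
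$i$ to $k$ starts outside the interval $[j,\ell]$, ends inside it, and avoids $j$
and $\ell$. So it has an edge $\{r,s\}$ with $r\notin[j,\ell]$ and $j<s<\ell$.
Exactly one of $j$ and $\ell$ lies between $r$ and $s$. A path from $j$ to $\ell$
avoids $r$ and $s$, so it has an edge with exactly one endpoint between $r$ and
$s$. This edge crosses $\{r,s\}$, although $P$ is stratified.
\end{proof}

\begin{lem}\label{lem-span}
Let $P\subseteq\N^n$ be stratified with entries at most $M\ge1$, and suppose
$K\subseteq\langle P\rangle$. Then there is a probe $\pi=(\varphi,\chi)$ with
$\ker\pi\subseteq\delta(\langle P\rangle)$ such that the quotient of any two
non-zero coefficients of $\chi$ has height at most $M^n$.
\end{lem}

\begin{proof}
Let $A$ be the space of linear forms on $\Q^n$ that vanish on $P$. We identify a
form $\psi$ with its coefficient vector $(\psi_1,\ldots,\psi_n)$. The support of
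each period lies in a single component. Therefore $A=\bigoplus_CA_C$, where $A_C$
consists of the forms in $A$ with support in the component $C$.

If a period $p$ has the support $\{i,j\}$ with $i\ne j$, then every $\psi\in A$
satisfies
\begin{equation}\label{eq-edge}
\psi_j=-\frac{p_i}{p_j}\,\psi_i .
\end{equation}
Hence, $A_C$ has dimension at most one, and each non-zero form in $A_C$ has
support exactly $C$. Call $C$ \emph{active} if $A_C\ne0$, and in this case fix a
generator $\psi^C$ of $A_C$.

Since $K\subseteq\langle P\rangle$, we have $\psi^C_i+\psi^C_j=0$ for every pair
$\{i,j\}$. Thus, every active component is a union of pairs. Distinct left pairs
cross, so by Lemma~\ref{lem-noncrossing} at most one active component contains a
left pair. If there is such a component $C$, let
$\varphi(u)=\sum_{i=1}^d\psi^C_iu_i$, and otherwise let $\varphi=0$. Likewise, at
most one active component $C'$ contains a right pair. If it exists, let
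$\chi(v)=\sum_{i=1}^d\psi^{C'}_{2d+i}v_i$, and otherwise let $\chi=0$. The case
$C=C'$ is allowed.

Every generator of some $A_C$ is now one of the two forms
\[
x\mapsto\varphi(x^{(1)}-x^{(2)}),\qquad x\mapsto\chi(x^{(3)}-x^{(4)}),
\]
or it is their sum. The common kernel of the forms in $A$ is $\langle P\rangle$.
For $\pi=(\varphi,\chi)$ we thus get
$\ker(\pi\circ\delta)\subseteq\langle P\rangle$. As $\delta$ is surjective, this
implies $\ker\pi\subseteq\delta(\langle P\rangle)$.

Finally, two non-zero coefficients of $\chi$ are entries of $\psi^{C'}$ at two
vertices of $C'$. These are joined by a path with fewer than $n$ edges. By
\eqref{eq-edge}, their quotient is a product of fewer than $n$ fractions of
height at most $M$.
\end{proof}

The two steps combine as follows.

\begin{proof}[Proof of Proposition~\ref{prop-necessary}]
Lemma~\ref{lem-certified} yields a set $P$, which is stratified because it is a
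subset of a stratified set. Let $\pi$ be the probe from Lemma~\ref{lem-span}. If
$\pi(z)\in\pi(V)$ for some $V\in\cV$, then
$z\in V+\ker\pi\subseteq V+\delta(\langle P\rangle)$. This contradicts
Lemma~\ref{lem-certified}(ii).
\end{proof}

\subsection{From probes to periods}
For the other direction, we first show that a single probe can be evaluated by a
context-free language.

\begin{prop}\label{prop-probe}
For every arrangement $\cV$ and every probe $\pi$, the set
\[
S_\pi=\{x\in\N^n\mid\pi\text{ separates }\delta(x)\text{ from }\cV\}
\]
is stratifiable.
\end{prop}

\begin{proof}
Let $\pi=(\varphi,\chi)$, where we may assume that both forms have integer
coefficients. The set $R=\Z^2\setminus\bigcup_{V\in\cV}\pi(V)$ is definable in
Presburger arithmetic, and $S_\pi=\{x\in\N^n\mid\pi(\delta(x))\in R\}$. We split
$R$ along the four quadrants and change the signs of $\varphi$ and $\chi$
accordingly. By Theorem~\ref{thm-GS}, it then suffices to show that
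\[
L=L(\{x\in\N^n\mid\pi(\delta(x))\in R\})
\]
is context-free for every semilinear set $R\subseteq\N^2$.

Every finite subset of $\N^2$ is stratified, so
$L_R=\{\alpha^s\beta^t\mid(s,t)\in R\}$ is context-free. The \emph{weight} of a
word over $\{\alpha,\bar\alpha\}$ is the number of occurrences of $\alpha$ minus
the number of occurrences of $\bar\alpha$. Let $D_\alpha$ be the context-free
language of all words of weight zero. For $s\ge0$, the words of weight $s$ are
exactly those in $D_\alpha(\alpha D_\alpha)^s$: cut the word at the first
positions where the weight of the prefix reaches $1,\ldots,s$. We use the same
notation for $\{\beta,\bar\beta\}$.

Let $\sigma$ be the context-free substitution with
$\sigma(\alpha)=\alpha D_\alpha$ and $\sigma(\beta)=D_\beta\beta$. Then
$L'=D_\alpha\,\sigma(L_R)\,D_\beta$ is context-free. It consists of all words
$ww'$ with $w\in\{\alpha,\bar\alpha\}^*$ and $w'\in\{\beta,\bar\beta\}^*$ whose
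pair of weights belongs to $R$.

We now define a morphism $h$. For $i\le2d$, let $h(a_i)$ be a word over
$\{\alpha,\bar\alpha\}$ whose weight is the coefficient of $x_i$ in
$\varphi(x^{(1)}-x^{(2)})$. For $i>2d$, let $h(a_i)$ be a word over
$\{\beta,\bar\beta\}$ whose weight is the coefficient of $x_i$ in
$\chi(x^{(3)}-x^{(4)})$. Then $L=h^{-1}(L')\cap a_1^*\cdots a_n^*$, and this
language is context-free.
\end{proof}

This allows us to complete the proof of the criterion.

\begin{proof}[Proof of Theorem~\ref{thm-char}]
One direction is Proposition~\ref{prop-necessary}. For the other, suppose that
every vector outside $\bigcup\cV$ is separated by some probe. The vectors that a
probe $\pi$ does not separate from $\cV$ form the set
\[
N_\pi=\bigcup_{V\in\cV}\pi^{-1}(\pi(V)).
\]
This is a finite union of subspaces and thus a Zariski closed subset of
$\Q^{2d}$. By assumption, $\bigcap_\pi N_\pi=\bigcup\cV$. By Hilbert's basis
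theorem, there are finitely many probes $\pi_1,\ldots,\pi_m$ with
$N_{\pi_1}\cap\cdots\cap N_{\pi_m}=\bigcup\cV$. Hence,
$S(\cV)=S_{\pi_1}\cup\cdots\cup S_{\pi_m}$, which is stratifiable by
Proposition~\ref{prop-probe}.
\end{proof}

\begin{rem}\label{rem-single}
If $\cV=\{V\}$, then $S(\cV)$ is stratifiable. Indeed, for $z\notin V$ there is a
linear form $(u,v)\mapsto\varphi(u)+\chi(v)$ that vanishes on $V$ but not on $z$,
and $(\varphi,\chi)$ separates $z$ from $\cV$.
\end{rem}

\section{$\HQ$-hardness}\label{sec-hardness}

We now come to our main result.

\begin{thm}\label{thm-main}
From a polynomial $f\in\Z[X_1,\ldots,X_k]$ of degree $e\ge1$ one can compute an
arrangement $\cV_f$ such that $S_f=S(\cV_f)$ is stratifiable if and only if $f$
has a zero in $\Q^k$. The set $S_f$ lies in $\N^n$ with $n=4\binom{k+e}{e}+8$.
Hence, $\HQ$ many-one reduces to Ginsburg's problem.
\end{thm}

\subsection{The arrangement of a polynomial}
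Let $Y$ be a further variable, and let $U_0\subseteq\Q[X_1,\ldots,X_k]$ be the
space of polynomials of degree at most $e$. We work in the space
\[
U=U_0\oplus\Q\,Y\oplus\Q\,Yf\ \subseteq\ \Q[X_1,\ldots,X_k,Y].
\]
The sum is direct because $f$ is not constant. As a basis of $U$ we take the
monomials in $U_0$ together with $Y$ and $Yf$. This identifies $U$ with $\Q^d$,
where $d=\binom{k+e}{e}+2$.

Let $\mathcal{T}=\{1,X_1,\ldots,X_k,Y\}$. We define the following subspaces of
$U\times U$:
\begin{align*}
V_t&=\{(tu,u)\mid u\in U\text{ and }tu\in U\}\qquad(t\in\mathcal{T}),\\
V_*&=\Q\cdot(Yf,0).
\end{align*}
Finally, let $\cV'_f=\{V_t\mid t\in\mathcal{T}\}$ and
$\cV_f=\cV'_f\cup\{V_*\}$. Bases of these $k+3$ subspaces can be computed by
linear algebra, and for fixed $e$ this takes polynomial time.

\subsection{From zeros to probes}
Every point $w\in\Q^{k+1}$ defines the \emph{evaluation probe}
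$\pi_w(g,h)=(g(w),h(w))$.

\begin{lem}\label{lem-evaluation}
Let $z=(g,h)\in U\times U$.
\begin{enumerate}[label=(\roman*)]
\item If $z\notin\bigcup\cV'_f$, then $g-th$ is a non-zero polynomial for each
$t\in\mathcal{T}$.
\item If $(g-th)(w)\ne0$ for all $t\in\mathcal{T}$, then $\pi_w$ separates $z$
from $\cV'_f$.
\end{enumerate}
In particular, $S(\cV'_f)$ is stratifiable.
\end{lem}

\begin{proof}
If $g=th$, then $h$ and $th$ both lie in $U$, so $z\in V_t$. This shows (i). For
(ii), note that $\pi_w(V_t)\subseteq\Q\cdot(t(w),1)$. If $\pi_w(z)$ lies on this
line, then $g(w)=t(w)h(w)$. For finitely many non-zero polynomials there is a
rational point at which none of them vanishes. So the last claim follows from
(i), (ii), and Theorem~\ref{thm-char}.
\end{proof}

\begin{lem}\label{lem-complete}
If $f$ has a rational zero, then every $z\notin\bigcup\cV_f$ is separated from
$\cV_f$ by an evaluation probe.
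\end{lem}

\begin{proof}
Let $f(\xi)=0$ with $\xi\in\Q^k$, and let $z=(g,h)$. We distinguish two cases.

\medskip\noindent
{\em Case} $h\ne0$. By Lemma~\ref{lem-evaluation}(i), there is a rational point
$w$ at which neither $h$ nor any of the polynomials $g-th$ vanishes. Then $\pi_w$
separates $z$ from $\cV'_f$. Moreover, $\pi_w(V_*)\subseteq\Q\times\{0\}$, whereas
$h(w)\ne0$. So $\pi_w(z)\notin\pi_w(V_*)$.

\medskip\noindent
{\em Case} $h=0$. Write $g=g_0+\gamma Y+\gamma'Yf$ with $g_0\in U_0$ and
$\gamma,\gamma'\in\Q$. Since $z\notin V_*$, we have $g_0\ne0$ or $\gamma\ne0$. If
$g_0\ne0$, choose $\eta\in\Q^k$ with $g_0(\eta)\ne0$ and let $w=(\eta,0)$. If
$g_0=0$, let $w=(\xi,1)$. Either way,
\[
g(w)\ne0\qquad\text{and}\qquad(Yf)(w)=0.
\]
As $g-th=g$ for all $t$, the probe $\pi_w$ separates $z$ from $\cV'_f$ by
Lemma~\ref{lem-evaluation}(ii). Furthermore, $\pi_w(V_*)=\{0\}$ and
$\pi_w(z)\ne0$.
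\end{proof}

\subsection{From probes to zeros}
For the converse, it is enough to look at the single vector $z_0=(Y,0)$. It lies
in no $V_t$, because $u=0$ implies $tu=0$. It does not lie in $V_*$, because $Y$
and $Yf$ are linearly independent.

\begin{lem}\label{lem-sound}
If a probe $(\varphi,\chi)$ separates $z_0$ from $\cV_f$, then $\chi(1)\ne0$, and
\[
\xi=\Big(\frac{\chi(X_1)}{\chi(1)},\ldots,\frac{\chi(X_k)}{\chi(1)}\Big)
\]
is a rational zero of $f$.
\end{lem}

\begin{proof}
Let $\pi=(\varphi,\chi)$. The vector $\pi(z_0)=(\varphi(Y),0)$ lies in none of the
subspaces $\pi(V)$ with $V\in\cV_f$. Therefore $\varphi(Y)\ne0$, and none of these
subspaces contains $(1,0)$. For $V_*$, this means $\varphi(Yf)=0$.

A subspace of $\Q^2$ that does not contain $(1,0)$ is contained in a line
$\Q\cdot(\lambda,1)$. So for each $t\in\mathcal{T}$ there is $\lambda_t\in\Q$ with
\[
\varphi(tu)=\lambda_t\,\chi(u)\qquad\text{whenever }u,tu\in U.
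\]
For $t=1$ we obtain $\varphi=\lambda_1\chi$, and $\lambda_1\ne0$ because
$\varphi(Y)\ne0$. Hence $\chi(Y)\ne0$ and $\chi(Yf)=0$. With
$\mu_t=\lambda_t/\lambda_1$, we have
\begin{equation}\label{eq-eigen}
\chi(tu)=\mu_t\,\chi(u)\qquad\text{whenever }u,tu\in U.
\end{equation}
We apply \eqref{eq-eigen} three times.

For $t=Y$ and $u=1$, it gives $\mu_Y\chi(1)=\chi(Y)\ne0$. Thus, $\mu_Y\ne0$ and
$\chi(1)\ne0$.

For $t=Y$ and $u=f$, it gives $\mu_Y\chi(f)=\chi(Yf)=0$. Thus, $\chi(f)=0$.

For $t=X_j$ and $u=1$, it gives $\mu_{X_j}=\xi_j$. By induction on the degree,
\eqref{eq-eigen} then yields $\chi(m)=m(\xi)\,\chi(1)$ for every monomial
$m\in U_0$. By linearity, $f(\xi)\,\chi(1)=\chi(f)=0$, and so $f(\xi)=0$.
\end{proof}

The main theorem now follows.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
If $f$ has a rational zero, then $S_f$ is stratifiable by
Lemma~\ref{lem-complete} and Theorem~\ref{thm-char}. If $S_f$ is stratifiable,
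then Theorem~\ref{thm-char} provides a probe that separates $z_0$ from $\cV_f$,
and Lemma~\ref{lem-sound} provides a rational zero. A semilinear representation
of $S_f$ can be computed from $\cV_f$. Constant polynomials are mapped to a fixed
positive or negative instance.
\end{proof}

\begin{cor}\label{cor-intersection}
$\HQ$ many-one reduces to the following problem: given context-free grammars for
languages $L_1,L_2\subseteq a_1^*\cdots a_n^*$, is $L_1\cap L_2$ context-free?
\end{cor}

\begin{proof}
We have $S_f=S(\cV'_f)\cap S(\{V_*\})$. Both sets on the right are stratifiable,
by Lemma~\ref{lem-evaluation} and Remark~\ref{rem-single}. By
Remark~\ref{rem-re}, we can compute stratified representations for them, and
hence grammars. Now apply Theorems~\ref{thm-GS} and~\ref{thm-main}.
\end{proof}

\begin{rem}\label{rem-cubic}
The dimension $n$ depends only on $k$ and $e$. For instance, an algorithm for
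Ginsburg's problem in dimension $48$ would decide whether an affine plane cubic
has a rational point. Selmer's polynomial $f=3X_1^3+4X_2^3+5$ has zeros over the
reals and over every $p$-adic field, but none over $\Q$ \cite{Sel51}. So its
language $L(S_f)$ over $48$ letters is not context-free.
\end{rem}

\subsection{$\HQ$-membership}
On the instances that we have used, the lower bound is tight.

\begin{thm}\label{thm-equivalence}
The problem of deciding, for a given arrangement $\cV$, whether $S(\cV)$ is
stratifiable is Turing equivalent to $\HQ$.
\end{thm}

\begin{proof}
One reduction is Theorem~\ref{thm-main}. For the other, fix
$z=(z',z'')\in\Q^d\times\Q^d$. A probe $(\varphi,\chi)$ separates $z$ from $\cV$
if and only if for every $V\in\cV$ there are $a_V,b_V\in\Q$ such that
\[
a_V\varphi(z')+b_V\chi(z'')=1\qquad\text{and}\qquad a_V\varphi(u)+b_V\chi(v)=0
\]
for all $(u,v)$ in the given basis of $V$. This is a finite system of polynomial
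equations in the $a_V$, the $b_V$, and the coefficients of $\varphi$ and $\chi$.
One oracle query therefore tells us whether some probe separates $z$ from $\cV$.

We run two searches in parallel. The first looks for a stratified representation
of $S(\cV)$, as in Remark~\ref{rem-re}. The second looks for a rational vector
$z\notin\bigcup\cV$ that no probe separates from $\cV$. By
Theorem~\ref{thm-char}, exactly one of them succeeds.
\end{proof}

\section{Lower Bounds on Magnitudes}\label{sec-magnitude}

The solution sets studied in \cite{LZ16} have polynomial magnitude when the
underlying graph is a transitive forest. Stratified representations behave very
differently, because their periods have to spell out a rational zero.

\begin{thm}\label{thm-height}
If $S_f\subseteq\N^n$ has a stratified representation of magnitude at most
$M\ge1$, then $f$ has a rational zero all of whose coordinates have height at
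most $M^n$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop-necessary} to $z_0$, and then Lemma~\ref{lem-sound}.
The polynomials $1,X_1,\ldots,X_k$ belong to our basis of $U$. So each coordinate
$\chi(X_j)/\chi(1)$ is zero or a quotient of two non-zero coefficients of $\chi$.
\end{proof}

\begin{cor}\label{cor-double}
For every $k\ge2$ there is a stratifiable set $S_k\subseteq\N^n$ with $n=O(k^4)$
and the following properties:
\begin{enumerate}[label=(\roman*)]
\item $S_k$ is defined by a Boolean combination of linear equations of size
$k^{O(1)}$.
\item $S_k$ has a semilinear representation of magnitude $2^{k^{O(1)}}$.
\item Every stratified representation of $S_k$ has magnitude at least
$2^{2^{k-1}/n}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $S_k=S_f$ for the polynomial
\[
f=(X_1-2)^2+\sum_{j=1}^{k-1}(X_{j+1}-X_j^2)^2 .
\]
It has degree four and exactly one rational zero, whose last coordinate is
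$2^{2^{k-1}}$. So $S_k$ is stratifiable by Theorem~\ref{thm-main}, and (iii)
follows from Theorem~\ref{thm-height}. Property (i) holds because equations for
the subspaces in $\cV_f$ can be computed in polynomial time.

For (ii), note that $S_k$ is a finite union of sets
$\{x\in\N^n\mid Bx\ge\mathbf{1}\}$. Here, $\mathbf{1}$ is the all-ones vector and
$B$ is an integer matrix with $k+3$ rows and entries of polynomial bit length.
Such a set is the projection to $x$ of the non-negative integer solutions of
$Bx-s-y\mathbf{1}=0$ with $y=1$. Each of these is a sum of one minimal solution
with $y=1$ and some minimal non-zero solutions with $y=0$. By a theorem of
Pottier \cite{Pot91}, the entries of a minimal non-zero solution of a homogeneous
system of rank $\rho$ sum to at most $(1+c)^\rho$, where $c$ is the largest sum of
absolute values in a row. This gives (ii).
\end{proof}

\section{Open problems}

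Ginsburg's problem lies between $\HQ$ and the halting problem, by
Theorem~\ref{thm-main} and Remark~\ref{rem-re}. We do not have a direct reduction
to $\HQ$ for arbitrary semilinear sets. Theorem~\ref{thm-equivalence} uses that
the sets $N_\pi$ are Zariski closed, so that a failure is witnessed by a rational
vector. In the presence of inequalities, one seems to need information on the
density of rational points and not only on their existence.

Our construction needs many letters, and we have made no attempt to save any. It
would be interesting to know in which small dimensions Ginsburg's problem can be
solved without deciding the existence of rational points on curves of positive
genus (compare Remark~\ref{rem-cubic}).

Ginsburg and Ullian \cite{GU66} showed that $L(S)$ has an unambiguous grammar if
and only if $S$ is a finite disjoint union of linear sets with stratified and
linearly independent periods. The sets $S_\pi$ in the proof of
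Theorem~\ref{thm-char} overlap. Our reduction therefore says nothing about
whether inherent ambiguity is decidable for bounded context-free languages.

\end{document}
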